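# Stable fields of finite weight are separably closed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Krupiński and Pillay that an infinite stable field whose generic type has finite weight is separably closed. The proof rests on a counting inequality for generic elements of a division ring, which also holds in simple and rosy theories. In a simple theory, an infinite division ring whose generics have finite weight is a bounded field with trivial Brauer group.

## 1. Introduction

The stable fields conjecture says that every infinite stable field is separably closed. In 2009 Krupiński and Pillay conjectured that this holds at least when the generic type has finite weight [KP, Conjecture 0.3].

The *generic weight* of a definable division ring is the weight of any generic type of its additive group. Arbitrary extra structure is allowed. A field is *bounded* if it has finitely many separable extensions of each degree.

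### Previous results

An infinite stable field was known to be separably closed in the following cases:

- it is $\omega$-stable (Macintyre [Ma]) or superstable (Cherlin–Shelah [CS]), or its generic type is semiregular (see [KP]);
- its generic weight is $1$ (Krupiński–Pillay [KP]);
- it has finite dp-rank (Halevi–Palacín [HaP]);
- it is large (Johnson–Tran–Walsberg–Ye [JTWY]);
- it is strongly stable, meaning that *every* type has finite weight (Johnson–Ye [JY], 2026);
- it has positive characteristic, or is elementarily equivalent to an ultraproduct of fields of positive characteristic (Conant–Freitag–Terry–Ye [CFTY], 2026).

For finite generic weight $w$, it was known that the $q$-th power map is surjective for all but at most $w$ primes $q$ [KP, Corollary 2.2].

Finite generic weight is a condition on a single type, and is weaker than strong stability. The proof in [JY] ends by producing a definable finite-to-one map $K^{N+1}\to K^N$. Such a map is compatible with finite generic weight. For example, a separably closed field of infinite imperfection degree has generic weight $1$, and it carries the injection $(x,y)\mapsto x^p+ty^p$ for $t\notin K^p$.

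Beyond stability, supersimple fields are bounded [PP] and have trivial Brauer group, and supersimple division rings are commutative [PSW]. Large simple fields are bounded, and have trivial Brauer group if perfect [PW]. Large rosy fields are bounded [KMW].

Hempel and Palacín [HeP] proved that a division ring of generic weight $1$ in a simple theory is commutative. They also proved that superrosy division rings, and those of finite burden, have finite dimension over the centre. Milliet obtained the latter conclusion for division rings of positive characteristic in simple theories (see [Mi]).

### New results

**Theorem A.** *An infinite field of finite generic weight, definable in a stable theory, is separably closed.*

This proves the Krupiński–Pillay conjecture. In view of [CFTY], the new case is characteristic $0$, although our proof is the same in all characteristics. We do not settle the stable fields conjecture when the generic weight is infinite.

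**Theorem B.** *Let $D$ be an infinite division ring of finite generic weight, definable in a simple theory. Then $D$ is a bounded field, and every finite extension of $D$ has trivial Brauer group.*

**Theorem C.** *Let $D$ be an infinite division ring of finite generic thorn-weight, definable in a rosy theory. Then $D$ has finite dimension over its centre, and the centre is bounded.*

The real quaternions show that commutativity can fail in Theorem C.

All types have finite weight in a strong simple theory [Ad], and finite thorn-weight in a strongly dependent rosy theory [OU]. So Theorems B and C apply to every infinite division ring definable in such theories. Strongly stable fields are perfect [KP, Proposition 2.3], so we also obtain that *every infinite strongly stable division ring is an algebraically closed field*.

### Method

Our argument resembles one of Conant and Pillay [CP, Proposition 2.5 and Lemma 3.1]. Near types of $U$-rank one, weight is an additive dimension. The weight of a group therefore caps the dimension of a single element, however many rank-one pieces are multiplied together to form it.

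Their argument needs a bound on the weights of all types in the group. Ours uses only the generic type, and has two ingredients.

1. We work with types of weight one (Section 2).
2. We measure an arbitrary element $b$ through the generic element $b+u$, where $u$ is a new generic (Section 3).

We then show that field operations cannot increase the resulting dimension. A failure of separable closedness produces a finite separable extension across which the dimension increases. Taking $w+1$ independent copies gives an increase of at least $w+1$. By the primitive element theorem, a single element accounts for the whole increase, but a single element has dimension at most $w$.

## 2. Weight as a dimension

We work in a monster model of $T=T^{\mathrm{eq}}$, and parameter sets are small. Either $T$ is simple and $\downarrow$ is forking independence, or $T$ is rosy and $\downarrow$ is thorn-independence.

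We use the usual properties of $\downarrow$: invariance, symmetry, monotonicity, transitivity, finite character, extension and local character. We also use that $e\downarrow_A e$ if and only if $e\in\operatorname{acl}(A)$.

The weight $\operatorname{wt}(a/A)$ is the supremum of the sizes of $B$-independent families $(b_i)$ such that $B\supseteq A$, $a\downarrow_A B$, and $a\not\downarrow_B b_i$ for all $i$. The $b_i$ may be taken to be finite tuples. The following facts are standard ([Wa, §5.2], [OU, §2]).

- **(W1)** Weight is preserved by interalgebraicity and by independent extension of the base. It is $0$ exactly for algebraic types.
- **(W2)** If $a\downarrow_A b$, then $\operatorname{wt}(ab/A)=\operatorname{wt}(a/A)+\operatorname{wt}(b/A)$.

Transitivity also gives, for $B\subseteq C$:

$$a\downarrow_B C\ \text{ and }\ a\not\downarrow_B e\quad\Longrightarrow\quad a\not\downarrow_C e. \tag{1}$$

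Suppose $\operatorname{wt}(a/B)=w<\omega$. A *frame* for $a$ over $B$ is a $B$-independent tuple $e=(e_1,\dots,e_w)$ of finite tuples such that $\operatorname{wt}(e_i/B)=1$ and $a\not\downarrow_B e_i$ for every $i$. If $C\supseteq B$ and $ae\downarrow_B C$, then $e$ remains a frame over $C$.

The next two lemmas are a form of the known decomposition into types of weight one (see [Hy], [OU]). We include proofs to make clear that no assumption on other types is needed.

**Lemma 2.1.** *If $\operatorname{wt}(a/A)=w<\omega$, then $a$ has a frame over some $B\supseteq A$ with $a\downarrow_A B$.*

*Proof.* By the definition of weight, there are $B$ and $e$ satisfying all the requirements except possibly $\operatorname{wt}(e_i/B)=1$. Put $e'=(e_2,\dots,e_w)$. Call $C\supseteq B$ *admissible* if
$$a\downarrow_B C\qquad\text{and}\qquad e'\downarrow_B e_1C.$$
Over an admissible set, $e$ is still independent, every $e_i$ still depends on $a$ by (1), and the weights of $e_2,\dots,e_w$ are unchanged. It therefore suffices to find an admissible $C$ with $\operatorname{wt}(e_1/C)=1$, and then to treat the other indices in turn.

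The set $B$ is admissible, and so is the union of any chain of admissible sets. By local character, there is an admissible $C$ such that $e_1\downarrow_C C'$ for every admissible $C'\supseteq C$. Since $e_1$ depends on $a$ over $C$, we have $\operatorname{wt}(e_1/C)\geq1$.

Suppose $\operatorname{wt}(e_1/C)\geq 2$. Choose $C_1\supseteq C$ with $e_1\downarrow_C C_1$, and tuples $c\downarrow_{C_1}d$ that both depend on $e_1$ over $C_1$. By extension we may assume $C_1cd\downarrow_{Ce_1}ae'$. Transitivity gives
$$a\downarrow_B C_1\qquad\text{and}\qquad e'\downarrow_B e_1C_1cd.$$
Hence $c,d,e_2,\dots,e_w$ are $C_1$-independent, and each of $e_2,\dots,e_w$ depends on $a$ over $C_1$.

As $a$ has weight $w$, one of $c,d$, say $c$, is independent from $a$ over $C_1$. Then $C_1c$ is admissible and $e_1\not\downarrow_C C_1c$. This contradicts the choice of $C$. ∎

**Lemma 2.2.** *Let $e$ be a frame for $a$ over $B$. For every tuple $d$, we have $d\downarrow_B a$ if and only if $d\downarrow_B e$.*

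*Proof.* Suppose $\operatorname{wt}(x/B)=w$, and $y_1,\dots,y_w$ are $B$-independent and each depends on $x$ over $B$. Then
$$d\downarrow_B y_1\dots y_w\quad\Longrightarrow\quad d\downarrow_B x, \tag{2}$$
since otherwise $d,y_1,\dots,y_w$ would witness $\operatorname{wt}(x/B)>w$. Taking $x=a$ and $y=e$ proves the "if" direction.

Now suppose $d\downarrow_B a$. Choose $e^*\equiv_{Ba}e$ with $e^*\downarrow_{Ba}d$. Then $d\downarrow_B e^*$. Each $e_i^*$ depends on $a$, and hence on $e$ by the direction already proved. By (W2), $\operatorname{wt}(e/B)=w$. So (2), with $x=e$ and $y=e^*$, gives $d\downarrow_B e$. ∎

**Proposition 2.3.** *Let $S$ be a countable set of elements, each of the same finite weight $w$ over $A$. There are a pregeometry $(W,\operatorname{cl})$ and $w$-element sets $E(s)\subseteq W$, for $s\in S$, with the following properties.*

*(a) Elements $s_1,\dots,s_n\in S$ are $A$-independent if and only if $\dim\bigcup_i E(s_i)=nw$.*

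*(b) If $s_1,\dots,s_n\in S$ are $A$-independent and $s\in S\cap\operatorname{acl}(As_1\dots s_n)$, then $E(s)\subseteq\operatorname{cl}\bigl(\bigcup_iE(s_i)\bigr)$.*

*Proof.* We first find one base over which all elements of $S$ have frames. Enumerate $S$ as $t_0,t_1,\dots$ and put $B_0=A$.

At stage $i$, apply Lemma 2.1 to $t_i$ over $B_i$, obtaining $B_{i+1}$ and a frame. By extension over $B_it_i$ and transitivity, we may assume that $B_{i+1}$ is independent over $B_i$ from $S$ together with all earlier frames.

Put $B=\bigcup_iB_i$. All the chosen frames are frames over $B$. Also $S\downarrow_A B$, so independence of elements of $S$ is the same over $A$ as over $B$.

Let $E(s)$ be the set of entries of the frame of $s$, and put $W=\bigcup_sE(s)$. Let $I,J\subseteq W$ be finite and $B$-independent, with $|I|<|J|$. By (W2), $\operatorname{wt}(I/B)=|I|$, so some member of $J$ is independent from $I$. That member is not in $I$, because it is nonalgebraic. Thus the $B$-independent subsets of $W$ are the independent sets of a pregeometry.

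If $e,f$ are frames for tuples $x,y$ over $B$, then Lemma 2.2 gives
$$x\downarrow_B y\iff e\downarrow_B y\iff e\downarrow_B f.$$
When these conditions hold, $ef$ is a frame for $xy$, by (W2). Induction now proves (a). It also shows that the concatenated frames of independent $s_1,\dots,s_n$ form a frame for $(s_1,\dots,s_n)$.

In (b), each member of $E(s)$ depends on $s$, and hence on $(s_1,\dots,s_n)$. By Lemma 2.2 it depends on the concatenated frame, so it lies in the closure of that frame. ∎

## 3. The counting inequality

Let $D$ be an infinite definable division ring. After naming parameters, we assume it is $\emptyset$-definable.

An element $g$ of $(D^d,+)$ is *generic over $A$* if $g+h\downarrow Ah$ whenever $h\in D^d$ and $g\downarrow_A h$. We use the following standard facts ([Wa, §4.1] for simple theories, [EKP, §1] for rosy theories).

- Generics exist over every set, and are nonalgebraic.
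- For $A\subseteq B$, the element $g$ is generic over $B$ if and only if it is generic over $A$ and $g\downarrow_A B$.
- Genericity over $A$ is preserved by $A$-definable translations and $A$-definable group isomorphisms.
- A tuple in $D^d$ is generic over $A$ if and only if its entries are $A$-independent generics of $D$.

In particular, if $g\in D$ is generic over $A$ and $0\neq c\in D\cap\operatorname{dcl}(A)$, then $g+c$, $cg$ and $gc$ are generic over $A$.

If $g,h\in D$ are independent generics, then
$$\operatorname{wt}(g)=\operatorname{wt}(g/h)=\operatorname{wt}(g+h/h)=\operatorname{wt}(g+h),$$
and symmetrically for $h$. So all generics have the same weight.

**Lemma 3.1.**

*(a) Let $\sim$ be an $A$-definable equivalence relation on $D^d$, and let $X\subseteq D^d$ be type-definable over $A$. If every $c\in X$ is equivalent to a tuple generic over $Ac$, then $X$ meets only finitely many classes.*

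*(b) An $A$-definable subgroup of $(D,+)$ or of $D^\times$ that contains a generic over $A$ has finite index.*

*Proof.* (a) Let $b\sim c$ with $b$ generic over $Ac$. The common class of $b$ and $c$ is an imaginary in $\operatorname{dcl}(Ab)\cap\operatorname{dcl}(Ac)$. Since $b\downarrow_A c$, it lies in $\operatorname{acl}(A)$. So $X$ is covered by a small set of classes, and hence by finitely many, by compactness.

(b) Let $c$ be an element of the ambient group. By extension, the subgroup contains some $g$ generic over $Ac$. Then $c+g$, respectively $cg$, is generic over $Ac$ and lies in the coset of $c$. Apply (a). ∎

**From now on, $D$ has finite generic weight $w$.**

**Theorem 3.2 (counting inequality).** *Let $a_1,\dots,a_n\in D$ be independent generics over $A$. Let $b^1,\dots,b^k$ be finite tuples from $D$, of total length $m$, and suppose that $r$ of these tuples are not generic over $A$. Assume that every $a_i$ lies in the division subring generated by $D\cap\operatorname{dcl}(A)$ and the entries of the $b^j$. Then*
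$$nw\le mw-r.$$

The proof uses the fact that $u$ and $b+u$ are dependent when $u$ is a new generic and $b$ is not generic, as in [KP, Remark 1.1]. The computation with elements masked by new generics resembles circuit randomization in cryptography [Be].

*Proof.* Choose a finite set $C\subseteq D\cap\operatorname{dcl}(A)$ such that the division ring $F_0$ generated by $C$ and the $b^j$ contains all the $a_i$. Let $U$ be a countably infinite set of independent generics over $AF_0$. Let $F$ be the countable division ring generated by $F_0\cup U$.

For each finite $X\subseteq F$, all but finitely many $u\in U$ are generic over $AX$. Call such a $u$ *fresh for $X$*.

Let $S$ be the set of elements of $F$ that are generic over $A$, and apply Proposition 2.3 to $S$. For a set or tuple $X$ of elements of $S$, write $E(X)=\bigcup_{s\in X}E(s)$.

Choose pairwise disjoint tuples $u^j$ of distinct elements of $U$, with $|u^j|=|b^j|$. Put $c^j=b^j+u^j$. The entries of $c^j$ belong to $S$. Define
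$$\Phi=\operatorname{cl}\bigl(E(U)\cup E(c^1)\cup\dots\cup E(c^k)\bigr),\qquad G=\{s\in S:E(s)\subseteq\Phi\}.$$
Then $U\subseteq G$, and Proposition 2.3(b) gives the following rule:

$$\text{if } g,h\in G \text{ and } g\downarrow_A h,\text{ then } S\cap\operatorname{acl}(Agh)\subseteq G. \tag{3}$$

Let $R$ be the additive group generated by $G$, and let $H$ be the multiplicative group generated by $G$.

*Step 1: $R\cap S\subseteq G$.* Let $s=\sum_{i=1}^l\varepsilon_ig_i\in S$, where $g_i\in G$ and $\varepsilon_i=\pm1$. Take $u$ fresh for $g_1,\dots,g_l$, and put
$$s_j=u+\sum_{i\le j}\varepsilon_ig_i\qquad(0\le j\le l).$$
Each $s_j$ is generic over $Ag_1\dots g_l$. So $s_j\in S$, and $s_j\downarrow_A g_{j+1}$ for $j<l$. Starting from $s_0=u$, rule (3) gives $s_j\in G$ for all $j$. Thus $u+s\in G$.

Since $s$ is generic over $A$ and independent from $u$, the element $u+s$ is generic over $Au$. Applying (3) to $u$ and $u+s$ gives $s\in G$.

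*Step 2: $H\cap S\subseteq G$.* Let $s=g_1^{\varepsilon_1}\cdots g_l^{\varepsilon_l}\in S$, and take $u$ fresh for the $g_i$. The partial products $ug_1^{\varepsilon_1}\cdots g_j^{\varepsilon_j}$ are generic over $Ag_1\dots g_l$, so (3) puts them successively in $G$. The last one, $us$, is generic over $Au$. Applying (3) to $u$ and $us$ gives $s\in G$.

*Step 3: $R\setminus\{0\}\subseteq H$.* Let $z=\sum_i\varepsilon_ig_i\neq0$, and take $u$ fresh for the $g_i$. Step 2 gives $g_iu\in G$ for each $i$. Hence $zu\in R\cap S\subseteq G$, and $z=(zu)u^{-1}\in H$.

*Step 4: $H\subseteq R$.* Let $h\in H$. Take $u$ fresh for $h$, and then $v$ fresh for $h,u$. Step 2 gives $hv,uv\in G$. Step 1 then gives $(h+u)v\in G$. By Step 2 again,
$$h+u=\bigl((h+u)v\bigr)v^{-1}\in G.$$
So $h=(h+u)-u\in R$.

*Step 5: $G=S$.* By Steps 3 and 4, $R=H\cup\{0\}$ is a division subring of $F$. It contains $U$ and the entries of the $c^j$, and hence the entries of the $b^j$. For $\gamma\in C$ and $u\in U$, Proposition 2.3(b) gives $\gamma+u\in G$, so $\gamma\in R$. Therefore $R=F$, and Step 1 gives $G=S$. In particular $E(a_i)\subseteq\Phi$ for all $i$.

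*Step 6: counting.* Let $\rho$ denote dimension over $E(U)$. The $a_i$ together with $U$ are independent over $A$. By Proposition 2.3(a) and Step 5,
$$nw=\rho\bigl(E(a_1,\dots,a_n)\bigr)\le\rho(\Phi)\le\sum_j\rho\bigl(E(c^j)\bigr).$$

Write $l_j=|b^j|$. We always have $\rho(E(c^j))\le l_jw$.

Suppose $b^j$ is not generic over $A$. Then the $2l_j$ entries of $c^j,u^j$ are not independent over $A$. Otherwise $c^j$ would be generic over $Au^j$, and so would $b^j=c^j-u^j$. By Proposition 2.3(a),
$$\dim\bigl(E(c^j)\cup E(u^j)\bigr)\le 2l_jw-1,\qquad \dim E(u^j)=l_jw.$$
Hence $\rho(E(c^j))\le l_jw-1$. Summing over $j$ gives $nw\le mw-r$. ∎

## 4. Fields

In this section and the next, $D=K$ is commutative. The following theorem extends [KP, Lemma 1.5] from weight $1$ to any finite weight.

**Theorem 4.1.** *Let $k\subseteq K\cap\operatorname{dcl}(A)$ be a subfield, and let $a,b\in K^d$. If $a$ is generic over $A$ and its entries are separably algebraic over $k(b)$, then $b$ is generic over $A$.*

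*Proof.* Suppose $b$ is not generic over $A$. Put $N=w+1$, and take $A$-independent realizations $(a^1,b^1),\dots,(a^N,b^N)$ of $\operatorname{tp}(a,b/A)$. The $Nd$ entries of the $a^j$ are independent generics over $A$.

These entries generate a finite separable extension of $k(b^1,\dots,b^N)$ inside $K$. By the primitive element theorem, this extension is generated by one element $\theta\in K$.

Apply Theorem 3.2 to the tuples $b^1,\dots,b^N,\theta$. Here $n=Nd$, $m=Nd+1$ and $r\geq N$. So
$$Ndw\le (Nd+1)w-N,$$
that is, $N\le w$. This is a contradiction. ∎

For $b\in K^d$, write $P_b=X^d+b_{d-1}X^{d-1}+\dots+b_0$. The next argument follows the proof of [KP, Theorem 1.7].

**Lemma 4.2.** *Let $f\in K[X]$ be monic of degree $d$, with distinct roots and with coefficients in $A$. Put $L=K[X]/(f)$, and let $\alpha$ be the class of $X$. Let $(a_0,\dots,a_{d-1})\in K^d$ be generic over $A$, and let $P_b$ be the characteristic polynomial of $z=\sum_ia_i\alpha^i\in L$. Then $b$ is generic over $A$, and $K[X]/(P_b)\cong_K L$.*

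*Proof.* Let $k$ be the field generated by the coefficients of $f$, and let $\alpha_1,\dots,\alpha_d\in k^{\mathrm{sep}}$ be the roots of $f$. The roots of $P_b$ are the elements $z_j=\sum_ia_i\alpha_j^i$. They are distinct, because the $a_i$ are algebraically independent over $k$.

Thus $P_b$ is the minimal polynomial of $z$, which gives the isomorphism. Moreover, each $z_j$ is separably algebraic over $k(b)$. The Vandermonde matrix $(\alpha_j^i)$ is invertible over $k^{\mathrm{sep}}$, so each $a_i$ is also separably algebraic over $k(b)$. Apply Theorem 4.1. ∎

**Proof of Theorem A.** Let $f\in K[X]$ be monic, irreducible and separable, of degree $d$. Let $f'$ be a product of $d$ distinct monic linear polynomials over $K$. Let $A$ be a model containing the coefficients of both.

Lemma 4.2 gives $b,b'\in K^d$, both generic over $A$, such that $P_b$ is irreducible and $P_{b'}$ splits over $K$.

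The additive group of an infinite stable field is connected [Po, Theorem 5.10], so $K^d$ has a unique generic type over $A$. Thus $b\equiv_Ab'$. The polynomial $P_b$ is therefore both irreducible and split, so $d=1$. ∎

Without stability, the same lemma gives boundedness.

**Proposition 4.3.** *The field $K$ is bounded. The following subgroups have finite index in $K^\times$:*

*(a) $(K^\times)^\ell$, for every prime $\ell\neq\operatorname{char}K$;*

*(b) $N_{L/K}(L^\times)$, for every finite separable extension $L/K$.*

*Proof.* Put $b\sim c$ if $K[X]/(P_b)\cong_KK[X]/(P_c)$. This is a $\emptyset$-definable equivalence relation on $K^d$. By Lemma 4.2, every $c$ for which $P_c$ has distinct roots is equivalent to a tuple generic over $c$. Lemma 3.1(a) now shows that $K$ is bounded.

If $g$ is generic, so is $g^\ell$, by Theorem 4.1. In Lemma 4.2, the norm of $z$ is $\pm b_0$, which is generic over $A$. So (a) and (b) follow from Lemma 3.1(b). ∎

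## 5. The Brauer group

In this section $T$ is simple and $\downarrow$ is forking independence. We follow the strategy of Pillay, Scanlon and Wagner [PSW], with an additional argument because $K$ may be imperfect. The first lemma is due to them and does not use weight.

**Lemma 5.1.** *Let $H\le K^\times$ be definable and of finite index. For any cosets $H_1,H_2$ of $H$, we have $K^\times\subseteq H_1+H_2$.*

*Proof.* Work over a model $M$ over which $H$ is defined. Every coset of $H$ has a representative in $M$. Fix a generic type $q$ over $M$.

We first show that every coset contains the difference of two independent realizations of $q$. Take independent generics $g\equiv_M g'$. After multiplying both by an element of $K(M)^\times$, we may assume that $g-g'$ lies in the given coset.

Take $x\models q$ independent from $g$, and put $y=x-g$. Then $y\downarrow_M g$. By the independence theorem, there is $y^*\downarrow_Mgg'$ with
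$$(y^*,g)\equiv_M(y,g)\equiv_M(y^*,g').$$
The elements $y^*+g$ and $y^*+g'$ are independent realizations of $q$, and their difference is $g-g'$.

Now let $H_3$ be any coset, and choose independent $x_1,x_3\models q$ with $x_1-x_3\in H_3$. By what we have just shown and the independence theorem, there is $x_2\models q$ with $x_1-x_2\in H_1$ and $x_2-x_3\in H_2$. So $H_1+H_2$ meets $H_3$. It is invariant under multiplication by $H$, so it contains $H_3$. ∎

**Lemma 5.2.** *Let $L/K$ be cyclic of prime degree $\ell$. Assume that either $\ell=\operatorname{char}K$ or $K$ contains a primitive $\ell$-th root of unity. Then $N_{L/K}$ is surjective.*

*Proof.* In the Kummer case, write $L=K(\alpha)$ with $\alpha^\ell=a\in K$. Then $N_{L/K}(x-y\alpha)=x^\ell-ay^\ell$. Apply Lemma 5.1 to $H=(K^\times)^\ell$, which has finite index by Proposition 4.3.

Suppose $\ell=p=\operatorname{char}K$. We use the Artin–Schreier symbol $[a,b)\in\operatorname{Br}(K)$, defined for $a\in K$ and $b\in K^\times$ [Se, XIV §5]. It is additive in $a$ and multiplicative in $b$. It vanishes exactly when $b$ is a norm from $K[X]/(X^p-X-a)$. In particular $[b,b)=0$.

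Put
$$H=\{h\in K^\times:[a,h)=0\text{ for all }a\in K\}.$$
By Proposition 4.3, $H$ is the intersection of finitely many norm groups, each of finite index. So $H$ is definable and of finite index.

For $b\in K^\times$ and $h\in H$, we have $[bh,b)=[bh,bh)=0$. By Lemma 5.1, every $a\in K^\times$ has the form $bh+bh'$ with $h,h'\in H$. Hence $[a,b)=0$ for all $a$ and $b$, and the norm is surjective. ∎

**Proposition 5.3.** *Every finite extension of $K$ has trivial Brauer group.*

*Proof.* An extension of degree $d$ is definable, with additive group $K^d$. Its generic weight is therefore $dw$, and all the results above apply to it. So it suffices to prove $\operatorname{Br}(K)=0$.

The Brauer group is torsion, so suppose that $\beta\in\operatorname{Br}(K)$ has prime order $\ell$. Choose a finite Galois extension $L/K$ that splits $\beta$ and, if $\ell\ne\operatorname{char}K$, contains the $\ell$-th roots of unity.

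Let $K_0$ be the fixed field of a Sylow $\ell$-subgroup of $\operatorname{Gal}(L/K)$. Since $[K_0:K]$ is prime to $\ell$, we have $\beta_{K_0}\neq0$. If $\ell\ne\operatorname{char}K$, then $K_0$ contains the $\ell$-th roots of unity.

Choose a tower $K_0\subset\dots\subset K_s=L$ of cyclic extensions of degree $\ell$. The kernel of $\operatorname{Br}(K_i)\to\operatorname{Br}(K_{i+1})$ is isomorphic to $K_i^\times/N(K_{i+1}^\times)$, which is trivial by Lemma 5.2. Hence $\beta_L\neq0$, a contradiction. ∎

## 6. Division rings

We return to the general setting of Section 3. Let $Z$ be the centre of $D$, and let $C(a)$ be the centralizer of $a$. Let $\mathcal T$ be the type-definable set of elements transcendental over $Z$. We use two classical facts.

- A division ring that is algebraic of bounded degree over its centre has finite dimension over it (Jacobson [Ja]).
- If $a\in\mathcal T$, then $D$ has infinite dimension as a left $C(a)$-space (the centralizer theorem, [La, §15]).

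For $a\in\mathcal T$, the division ring $C(a)$ is infinite. So a proper left $C(a)$-subspace of $D$ has infinite additive index, and Lemma 3.1(b) gives:

$$\text{a proper $A$-definable left $C(a)$-subspace of $D$ contains no generic over $A$.} \tag{4}$$

The following standard lemma (compare [LL]) takes the place of the primitive element theorem.

**Lemma 6.1.** *Let $a\neq0$, and let $z_1,\dots,z_N$ be left linearly independent over $C(a)$. Then the matrix $(a^iz_j)$, with rows indexed by $1\le j\le N$ and columns by $0\le i<N$, is invertible.*

*Proof.* Put $\sigma(x)=axa^{-1}$. We show by induction on $N$ that the equations
$$\sum_j\lambda_j\sigma^i(z_j)=0\qquad(0\le i<N)$$
force all $\lambda_j=0$. This says that the rows are left linearly independent. The case $N=1$ is clear.

Given a nonzero solution, reorder and scale so that $\lambda_N=1$. Apply $\sigma^{-1}$ to equation $i+1$ and subtract the result from equation $i$. This gives
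$$\sum_{j<N}\bigl(\lambda_j-\sigma^{-1}(\lambda_j)\bigr)\sigma^i(z_j)=0\qquad(0\le i<N-1).$$
By induction, every $\lambda_j$ is fixed by $\sigma$, and so lies in $C(a)$. Equation $0$ now contradicts the independence of the $z_j$. ∎

Recall that if an invertible matrix has its entries in a division subring, then so does its inverse.

**Lemma 6.2.** *Let $a\in\mathcal T$.*

*(a) If $x$ is generic over $a$, then so is $x^{-1}ax$.*

*(b) The map $x\mapsto ax-xa$ is surjective on $D$.*

*Proof.* Put $N=w+1$.

(a) Take realizations $x_1,\dots,x_N$ of $\operatorname{tp}(x/a)$ that are independent over $a$. By (4) and the centralizer theorem, they are left linearly independent over $C(a)$. Put $y_j=x_j^{-1}ax_j$ and $\theta=\sum_jx_j$. Then
$$a^i\theta=\sum_jx_jy_j^i\qquad(0\le i<N).$$
The matrix $(y_j^i)=(x_j^{-1}a^ix_j)$ is invertible by Lemma 6.1. So every $x_j$ lies in the division ring generated by $a,\theta,y_1,\dots,y_N$.

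If $x^{-1}ax$ were not generic over $a$, then no $y_j$ would be. Theorem 3.2 would then give $Nw\le(N+1)w-N$, which is false.

(b) Choose $z_1,\dots,z_N$ left linearly independent over $C(a)$, and put $A=\{a,z_1,\dots,z_N\}$. Take independent realizations $x_1,\dots,x_N$ of one generic type over $A$. Put $y_j=ax_j-x_ja$ and $\theta=\sum_jx_jz_j$. Then
$$\sum_jx_ja^iz_j=a^i\theta-\sum_j\sum_{l<i}a^ly_ja^{i-1-l}z_j\qquad(0\le i<N).$$
By Lemma 6.1, every $x_j$ lies in the division ring generated by $A,\theta,y_1,\dots,y_N$. As in (a), Theorem 3.2 shows that the $y_j$ are generic over $A$.

The image of $x\mapsto ax-xa$ is an $A$-definable left $C(a)$-subspace containing $y_1$. By (4), it is all of $D$. ∎

**Proposition 6.3.** *The division ring $D$ has finite dimension over $Z$.*

*Proof.* Suppose not. By Jacobson's theorem and saturation, $\mathcal T$ is nonempty. We claim that for every $a\in\mathcal T$ there is $a'\in\mathcal T$ with $C(a)\subsetneq C(a')$.

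In characteristic $p>0$ we argue as in [Mi]. By Lemma 6.2(b), there is $x$ with $ax-xa=1$. Then $a^px-xa^p=pa^{p-1}=0$, so we can take $a'=a^p$.

Now suppose the characteristic is $0$. By Lemmas 6.2(a) and 3.1(a), $\mathcal T$ is a finite union of conjugacy classes. The group $\mathrm{SL}_2(\mathbb Q)$ acts on $\mathcal T$ by Möbius transformations. This action commutes with conjugation, so it permutes these classes. The group is generated by divisible subgroups, so it has no nontrivial finite quotient, and therefore it fixes each class.

Hence $g^{-1}ag=-a^{-1}$ for some $g$. This $g$ centralizes $a'=a-a^{-1}$ but not $a$. The claim follows.

We obtain an infinite strictly increasing chain of centralizers. Each is an infinite division ring, so each has infinite additive index in the next. By compactness, there is a sequence $(a_\alpha)_{\alpha<|T|^+}$ such that $C(a_\beta)$ is a subgroup of infinite index in $C(a_\alpha)$ whenever $\alpha<\beta$.

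Let $B$ be the set of all the $a_\alpha$. By saturation, we can choose nested additive cosets $e_\alpha$ of $C(a_\alpha)$ such that $e_{\alpha+1}\notin\operatorname{acl}(Be_{\le\alpha})$, and an element $x$ lying in all of them. Since $e_{\alpha+1}\in\operatorname{dcl}(Bx)$, we have
$$x\not\downarrow_{Be_{\le\alpha}}e_{\alpha+1}\qquad\text{for all }\alpha<|T|^+.$$
This contradicts local character. ∎

**Proof of Theorems B and C.** By Proposition 6.3, $(D,+)$ is definably isomorphic to $Z^m$ for some finite $m$. So $Z$ is infinite, and it has finite generic weight by (W2). By Proposition 4.3, $Z$ is bounded. This proves Theorem C.

In the setting of Theorem B, Proposition 5.3 also applies, so $Z$ and all its finite extensions have trivial Brauer group. Since $D$ is a finite-dimensional central division algebra over $Z$, it follows that $D=Z$. This proves Theorem B. ∎

The conclusions of Theorems A, B and C are preserved by elementary equivalence, so they hold in every model of $T$.

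## References

- [Ad] H. Adler, *Strong theories, burden, and weight*, preprint, 2007.
- [Be] D. Beaver, *Efficient multiparty protocols using circuit randomization*, CRYPTO '91.
- [CFTY] G. Conant, J. Freitag, C. Terry, J. Ye, *Progress on the stable fields conjecture*, arXiv:2611.31356.
- [CP] G. Conant, A. Pillay, *Stable groups and expansions of $(\mathbb Z,+,0)$*, Fund. Math. 242 (2018).
- [CS] G. Cherlin, S. Shelah, *Superstable fields and groups*, Ann. Math. Logic 18 (1980).
- [EKP] C. Ealy, K. Krupiński, A. Pillay, *Superrosy dependent groups having finitely satisfiable generics*, Ann. Pure Appl. Logic 151 (2008).
- [HaP] Y. Halevi, D. Palacín, *The dp-rank of abelian groups*, J. Symb. Log. 84 (2019).
- [HeP] N. Hempel, D. Palacín, *Division rings with ranks*, arXiv:1605.04118.
- [Hy] T. Hyttinen, *Remarks on structure theorems for $\omega_1$-saturated models*, Notre Dame J. Formal Logic 36 (1995).
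- [Ja] N. Jacobson, *Structure theory for algebraic algebras of bounded degree*, Ann. of Math. 46 (1945).
- [JTWY] W. Johnson, C.-M. Tran, E. Walsberg, J. Ye, *The étale-open topology and the stable fields conjecture*, J. Eur. Math. Soc. 26 (2024).
- [JY] W. Johnson, J. Ye, *Strongly stable fields*, arXiv:2610.41430.
- [KMW] E. Kaplan, A. Matthews, E. Walsberg, *Building trees in large fields*, arXiv:2607.16942.
- [KP] K. Krupiński, A. Pillay, *On stable fields and weight*, J. Inst. Math. Jussieu 10 (2011); arXiv:0909.5623.
- [La] T. Y. Lam, *A First Course in Noncommutative Rings*, Springer.
- [LL] T. Y. Lam, A. Leroy, *Vandermonde and Wronskian matrices over division rings*, J. Algebra 119 (1988).
- [Ma] A. Macintyre, *On $\omega_1$-categorical theories of fields*, Fund. Math. 71 (1971).
- [Mi] C. Milliet, *NIP, and NTP$_2$ division rings of prime characteristic*, arXiv:1903.00442.
- [OU] A. Onshuus, A. Usvyatsov, *Orthogonality and domination in unstable theories*, arXiv:0909.3753.
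- [Po] B. Poizat, *Stable Groups*, Amer. Math. Soc., 2001.
- [PP] A. Pillay, B. Poizat, *Corps et chirurgie*, J. Symb. Log. 60 (1995).
- [PSW] A. Pillay, T. Scanlon, F. Wagner, *Supersimple fields and division rings*, Math. Res. Lett. 5 (1998).
- [PW] A. Pillay, E. Walsberg, *Galois groups of large fields with simple theory*, with an appendix by P. Dittmann, arXiv:2011.10018.
- [Se] J.-P. Serre, *Local Fields*, Springer, 1979.
- [Wa] F. Wagner, *Simple Theories*, Kluwer, 2000.
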